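\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theoremA}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\ot}{\otimes}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\act}{\triangleright}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cT}{\mathscr{T}}
\renewcommand{\O}{\mathscr{O}}

\title[Cohomology for extensions of Hopf algebras]{Cohomology for extensions of Hopf algebras with integrable kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

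\begin{abstract}
Let $H\to Q$ be a surjection of finite dimensional Hopf algebras in characteristic $p>0$, with kernel $B$. We prove that finite generation of cohomology passes from $Q$ to $H$ whenever $B$ is an equivariant complete intersection in an algebra of finite homological dimension. The quotient $Q$ is otherwise arbitrary, and the extension need not split. The result applies to every cocommutative kernel on which $H$ acts by coalgebra maps, and to many commutative kernels. Its proof assumes no earlier finite generation theorem. The theorem of Friedlander and Suslin on finite group schemes, and the finite generation theorem of Friedlander and Negron for doubles of Frobenius kernels, are special cases.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$. We say that a finite dimensional Hopf algebra $H$ is \emph{of finite type} if $H^*(H,k)$ is a finitely generated algebra, and $H^*(H,M)$ is a finitely generated module over it for each finite dimensional $H$-module $M$. Our work concerns the following problem \cite{FS,EO}.

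\begin{conjecture}[The finite generation conjecture]
Every finite dimensional Hopf algebra is of finite type.
\end{conjecture}

Golod, Venkov and Evens treated finite groups (see \cite{Evens}). Friedlander and Parshall treated restricted enveloping algebras \cite{FP}, and Wilkerson treated connected graded cocommutative Hopf algebras \cite{Wilkerson}. The general cocommutative case is the theorem of Friedlander and Suslin \cite{FS}, which rests on universal classes constructed with strict polynomial functors. Touz\'e and van der Kallen extended it to reductive groups \cite{TvdK}.

Friedlander and Negron proved the conjecture for the Drinfeld double of a Frobenius kernel $\G_{(r)}$ in a smooth group $\G$ \cite{FN}. This double is an extension of $k\G_{(r)}$ by $\O(\G_{(r)})$. They obtain classes for the kernel by deforming it, and they take classes for the quotient from \cite{FS}. Their deformation method was developed further in \cite{Negron,NP,AJN}.

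Behind these results lies a general question, raised by Andruskiewitsch and Natale \cite{AN}: is an extension of two Hopf algebras of finite type again of finite type? The difficulty is to lift enough classes from the kernel. In \cite{FN,Negron} this is done for smash products with a finite group scheme, and \cite{AN} treats abelian extensions which are Morita equivalent to split ones.

In this paper we consider an arbitrary surjection of Hopf algebras $H\to Q$, with kernel $B=H^{\mathrm{co}\,Q}$. We call $B$ \emph{integrable} if, roughly, it is the quotient of an $H$-algebra of finite homological dimension by a central regular sequence whose span is $H$-stable. The precise conditions are in Definition~\ref{def:int}.

\begin{theoremA}[\ref{thm:main}]
If $Q$ is of finite type and $B$ is integrable, then $H$ is of finite type.
\end{theoremA}

Nothing is asked of $Q$ beyond finite type, and nothing is asked of the cocycle which defines the extension. For cocommutative kernels the hypothesis can be checked one layer at a time, and we obtain a relative form of the Friedlander--Suslin theorem.

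\begin{theoremA}[\ref{thm:cocomm}]
Let $B$ be a cocommutative normal Hopf subalgebra of $H$, and suppose that the adjoint action of $H$ respects the coproduct of $B$. If $H/B^+H$ is of finite type, then so is $H$.
\end{theoremA}

The case $H=B$ is the finite generation theorem of \cite{FS}, which thus receives a proof without polynomial functors or an embedding in $\mathrm{GL}_n$. On a commutative normal Hopf subalgebra, $H$ always acts through a finite group scheme $G$, though not necessarily by Hopf automorphisms. Here we prove the following.

\begin{theoremA}[\ref{thm:comm}, \ref{cor:frob}]
Let $B$ be a commutative normal Hopf subalgebra of $H$ which is a $G$-equivariant complete intersection. If $H/B^+H$ is of finite type, then so is $H$. This applies to $B\cong\O(\G_{(r)})$ when $G$ has height at most $r$ and acts compatibly on the local ring of $\G$ at the identity, and also when $B$ has a $G$-equivariant quasi-logarithm.
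\end{theoremA}

These results do not settle the conjecture, nor the extension question for arbitrary kernels. Example~\ref{ex:nonformal} shows what obstructs our argument when the span of the regular sequence is not stable.

The proof replaces $H$ by a differential graded (dg) algebra. We kill the augmentation ideal of $B$ in such a way that the regular sequence reappears as an exterior algebra of cycles. We then exchange these cycles for their Frobenius twists, on which $H$ acts through a finite group. After restriction to a Sylow subgroup the cycles are successively central, and they can be removed one at a time.

Several ingredients have earlier sources. The last step is a chain level version of Wilkerson's argument with an ascending chain of transgressions \cite{Wilkerson}. We use Tate's divided power construction \cite{Tate} and operators in the style of Gulliksen \cite{Gulliksen}. Trivializing an action by Frobenius twists is a device of \cite{FS}. The use of equivariant deformations comes from \cite{FN,Negron}, and the word ``integration'' from \cite{NP}.\subsection*{Organization}
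Section~\ref{sect:dg} contains three permanence results for dg algebras. In Section~\ref{sect:int} we define integrable kernels and construct their resolutions. The main theorem is proved in Section~\ref{sect:fg}. Sections~\ref{sect:cocomm} and~\ref{sect:comm} treat cocommutative and commutative kernels respectively.

\section{Dg algebras of finite type}\label{sect:dg}

Our dg algebras are augmented and concentrated in nonnegative homological degrees. Cohomology is taken with right modules, which makes no difference for Hopf algebras. A dg module is \emph{finite} if its total homology is finite dimensional. We write
\[
H^n(D,M)=\Ext^n_D(k,M)
\]
for the morphisms $k\to M[n]$ in the derived category. The algebra $H^*(D,k)$ acts on $H^*(D,M)$ by precomposition.

We say $D$ is \emph{of finite type} if $H^*(D,M)$ is a Noetherian graded $H^*(D,k)$-module for every finite $M$. This property is invariant under quasi-isomorphisms. By truncation, it suffices to test it on finite dimensional $H_0(D)$-modules. The cohomology of a Hopf algebra is graded commutative, so for Hopf algebras this agrees with the definition in the introduction.

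\subsection{Changing the algebra}

\begin{lemma}\label{lem:coind}
Let $D\to D'$ be a map of dg algebras such that $\RHom_D(D',M)$ is finite for every finite $D$-module $M$. If $D'$ is of finite type, then so is $D$.
\end{lemma}

\begin{proof}
The adjunction isomorphism $H^*(D,M)\cong H^*(D',\RHom_D(D',M))$ is linear over $H^*(D',k)$, which acts on the left side through $H^*(D,k)$.
\end{proof}

In particular, finite type passes to Hopf subalgebras, since a finite dimensional Hopf algebra is free over each of them.

\begin{lemma}\label{lem:sylow}
Let $A=\bigoplus_{g\in F}A_g$ be a finite dimensional augmented algebra which is strongly graded by a finite group $F$. Let $P\subset F$ have index prime to $p$, and put $A_P=\bigoplus_{g\in P}A_g$. Then $A$ is of finite type if and only if $A_P$ is.
\end{lemma}

\begin{proof}
The algebra $A$ is projective over $A_P$ on both sides, so one implication follows from Lemma~\ref{lem:coind}.

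For the other, write $1=\sum_ix_{g,i}y_{g,i}$ with $x_{g,i}\in A_g$ and $y_{g,i}\in A_{g^{-1}}$. The element
\[
[F:P]^{-1}\sum_{gP\in F/P}\ \sum_i x_{g,i}\ot y_{g,i}
\]
defines a bimodule splitting of the multiplication $A\ot_{A_P}A\to A$. This gives transfer maps $\mathrm{tr}:H^*(A_P,M)\to H^*(A,M)$ with $\mathrm{tr}(1)=1$ and
\[
\mathrm{tr}(\mathrm{res}(m)\,a)=m\,\mathrm{tr}(a),\qquad m\in H^*(A,M),\ a\in H^*(A_P,k).
\]
Hence each submodule $N\subset H^*(A,M)$ equals $\mathrm{tr}(\mathrm{res}(N)H^*(A_P,k))$. The ascending chain condition therefore passes from $A_P$ to $A$.
\end{proof}

\subsection{Removing a central cycle}

\begin{proposition}\label{prop:cycle}
Let $\theta\in D$ be a graded central cycle of odd degree, such that the kernel of multiplication by $\theta$ is $\theta D$. If $D/\theta D$ is of finite type, then so is $D$.
\end{proposition}

\begin{proof}
Put $e=|\theta|+1$. Let $\Gamma$ be the divided power algebra with basis $\gamma_0=1,\gamma_1,\gamma_2,\dots$, where $|\gamma_j|=je$. Form $\tilde D=D\ot\Gamma$ with $d\gamma_j=\theta\gamma_{j-1}$. The hypothesis on $\theta$ implies that $\tilde D\to D/\theta D$ is a quasi-isomorphism. So $\tilde D$ is of finite type, and $H_0(\tilde D)=H_0(D)$. Put $R=H^*(\tilde D,k)$.

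The functor $\Phi(X)=X\ot_D\tilde D$ preserves quasi-isomorphisms, and $\Phi(k)=\Gamma$ with zero differential. For a $\tilde D$-module $M$ we thus have
\[
H^*(D,M)=\Ext^*_{\tilde D}(\Gamma,M),
\]
and $a\in H^*(D,k)$ acts by precomposition with $\Phi(a)$.

Suppose $X$ is itself a $\tilde D$-module. Give $X\ot\Gamma$ the differential $d_X\ot1$, and let $\tilde D$ act through the $D$-algebra map
\[
\tilde D\to\tilde D\ot\Gamma,\qquad \gamma_j\mapsto\sum_i\gamma_i\ot\gamma_{j-i}.
\]
Then $x\mapsto x\ot1$ extends to a natural map $\Phi(X)\to X\ot\Gamma$. It is unitriangular, hence an isomorphism. Each graded ideal $J\subset\Gamma$ gives a natural submodule $X\ot J$.

\emph{Step 1: a class which lowers divided powers.} Let $J_i$ be the span of the $\gamma_j$ with $j\notin\{0,p^i\}$. It is an ideal, because $\binom{p^i}{j}=0$ in $k$ for $0<j<p^i$. The natural exact sequence
\[
0\to X[p^ie]\to X\ot(\Gamma/J_i)\to X\to0
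\]
has a connecting morphism which is natural in $X$. Its value $\kappa_i\in R$ at $X=k$ is therefore graded central.

The ideals $(\kappa_0,\dots,\kappa_i)$ stabilize, so for some $N$ there is a homogeneous relation $\kappa_N=\sum_{i<N}a_i\kappa_i$. Put $q=p^N$ and $J=\bigcap_{i\le N}J_i$. We have a triangle
\[
\bigoplus_{i\le N}k[p^ie]\longrightarrow\Gamma/J\longrightarrow k\overset{(\kappa_i)}{\longrightarrow}\bigoplus_{i\le N}k[p^ie+1].
\]
By the relation, the map $(-a_0,\dots,-a_{N-1},1)$ from the first term to $k[qe]$ extends to $\Gamma/J$. Composing with $\Gamma\to\Gamma/J$ gives a class $y\in H^{qe}(D,k)$ which sends $\gamma_q$ to $1$ on homology.

The operator $\gamma_j\mapsto\gamma_{j-1}$ is a natural chain endomorphism of $\Phi(X)$, for every $D$-module $X$. So it commutes with $\Phi(y)$ on homology, and we find
\begin{equation}\label{eq:shift}
H_*(\Phi(y))(\gamma_{j+q})=\gamma_j\qquad(j\ge0).
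\end{equation}

\emph{Step 2: leading terms.} Let $M$ be a finite dimensional $H_0(D)$-module. Let $\Gamma_{\le j}$ be the quotient of $\Gamma$ with basis $\gamma_0,\dots,\gamma_j$. It is the truncation $\tau_{\le je}\Gamma$. For degree reasons, every class in $\Ext^*_{\tilde D}(\Gamma,M)$ comes from some $\Gamma_{\le j}$.

Given a graded submodule $V\subset H^*(D,M)$, consider the classes $f\in\Ext^*_{\tilde D}(\Gamma_{\le j},M)$ whose pullback to $\Gamma$ lies in $V$. Let $L_j(V)\subset H^*(\tilde D,M)$ be the space of their restrictions to $k\gamma_j\subset\Gamma_{\le j}$. We make three observations.
\begin{enumerate}
\item[(a)] $L_j(V)$ is an $R$-submodule. Indeed, applying the functor $X\mapsto X\ot\Gamma_{\le j}$ to $a\in R$ gives a morphism compatible with $\Phi(\mathrm{res}\,a)$ on $\Gamma$ and with $a$ on $k\gamma_j$.
\item[(b)] $L_j(V)\subset L_{j+q}(V)$. Indeed, $\Phi(y)$ truncates to a morphism $\Gamma_{\le j+q}\to\Gamma_{\le j}[qe]$. By \eqref{eq:shift}, this restricts to the identity between the top pieces.
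\item[(c)] If $V\subset V'$ and $L_j(V)=L_j(V')$ for all $j$, then $V=V'$. This follows by induction on $j$, since a class on $\Gamma_{\le j}$ which vanishes on $k\gamma_j$ comes from $\Gamma_{\le j-1}$.
\end{enumerate}
Now let $V_1\subset V_2\subset\cdots$ be a chain of submodules. For each $0\le c<q$, the $R$-submodules $L_{c+jq}(V_i)$ of the Noetherian module $H^*(\tilde D,M)$ increase with both $i$ and $j$. Hence they are independent of $i$ for large $i$, uniformly in $j$. By (c) the chain stabilizes.
\end{proof}

\section{Integrable kernels}\label{sect:int}

In this section we fix a surjection $H\to Q$ of finite dimensional Hopf algebras. We use Sweedler's notation, with summation signs omitted. The \emph{kernel} is
\[
B=\{h\in H:\ h_1\ot h_2=h\ot1\text{ in }H\ot Q\}.
\]
It is a subalgebra with $\Delta(B)\subset H\ot B$, and it is stable under the adjoint action $h\act b=h_1bS(h_2)$. The algebra $H$ is free over $B$ on both sides, and $Q=H/B^+H$ \cite{Skryabin}. Every normal Hopf subalgebra is such a kernel.

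\subsection{Integrations}

Recall that a Yetter--Drinfeld module over a Hopf algebra has a left action $\act$ and a left coaction $x\mapsto x_{-1}\ot x_0$, subject to
\[
(h\act x)_{-1}\ot(h\act x)_0=h_1x_{-1}S(h_3)\ot h_2\act x_0.
\]
The kernel $B$, with coaction $\Delta$, is an algebra in Yetter--Drinfeld modules over $H$. It satisfies $bb'=(b_1\act b')b_2$.

\begin{definition}\label{def:int}
An \emph{integration} of $B$ consists of a Hopf quotient $\bar H$ of $H$, an algebra $U$ in Yetter--Drinfeld modules over $\bar H$, a surjective algebra map $\phi:U\to B$, and a finite dimensional subspace $W\subset\ker\phi$, such that:
\begin{enumerate}
\item $\phi$ is $H$-linear and $\bar H$-colinear, and $xy=(x_{-1}\act y)x_0$ for all $x,y\in U$;
\item $W$ is a submodule of coinvariant elements, and $(x_{-1}\act w)\ot x_0=w\ot x$ for all $x\in U$ and $w\in W$;
\item the map $U\ot\Lambda(W)\to B$ from the Koszul complex is a quasi-isomorphism;
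\item $k$ has a finite resolution by finitely generated projective right $U$-modules.
\end{enumerate}
We call $B$ \emph{integrable} if it has an integration.
\end{definition}

By (1) and (2) the space $W$ is central in $U$, so the Koszul complex in (3) makes sense. The basic example is $U(\n)\to u(\n)$ for a restricted Lie algebra $\n$, with $W$ spanned by the elements $x^p-x^{[p]}$. We verify it in Section~\ref{sect:cocomm}.

\subsection{The group scheme acting on $W$}

\begin{lemma}\label{lem:central}
Let $X$ be a finite dimensional module over a finite dimensional Hopf algebra $A$. Suppose that $a_1S(a_3)\ot a_2x=1\ot ax$ for all $a\in A$ and $x\in X$. Then the matrix coefficients of $X$ generate a central Hopf subalgebra $\O(G)\subset A^*$, for a finite group scheme $G$. For every $G$-module $Y$ and $A$-module $Z$, the flip $Y\ot Z\to Z\ot Y$ is $A$-linear.
\end{lemma}

\begin{proof}
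The hypothesis is equivalent to $a_1\ot a_2x=a_2\ot a_1x$, which says that the matrix coefficients are central in $A^*$. They generate a finite dimensional subbialgebra, hence a Hopf subalgebra. The last assertion restates centrality.
\end{proof}

Fix an integration of $B$. Since $W$ is a Yetter--Drinfeld module with trivial coaction, the lemma gives a central Hopf subalgebra $\O(G)\subset\bar H^*$. By conditions (1) and (2), the identity
\begin{equation}\label{eq:Btriv}
f(b_1)b_2=f(1)b\qquad(b\in B)
\end{equation}
holds for the matrix coefficients $f$ of $W$. Hence it holds for all $f\in\O(G)$.

Let $F=G/G^0$ be the finite group of components. We grade $H$ by
\[
H_g=\{h\in H:\ f(h_1)h_2=f(g)h\text{ for all }f\in\O(F)\},\qquad g\in F.
\]
The grading is strong, because $H\to kF$ is a surjection of Hopf algebras \cite[Ch.~8]{Montgomery}. By \eqref{eq:Btriv} the subalgebra $B$ lies in the identity component, so $Q$ inherits a strong $F$-grading. Centrality of $\O(F)$ in $\bar H^*$ gives
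\begin{equation}\label{eq:graded}
h_1\ot h_2\in\bar H\ot H_g\quad\text{for }h\in H_g,
\end{equation}
where the first factor is projected to $\bar H$.

\subsection{A resolution of the kernel}

Place $\Lambda(W)$ with generators in degree $1$, and the divided power algebra $\Gamma(W)$ with generators in degree $2$. A basis $w_a$ of $W$ gives generators $\xi_a$ of $\Lambda(W)$. It also gives commuting derivations $\partial_a$ of $\Gamma(W)$, which lower the divided powers of $w_a$ by one. Tate's complex $\Lambda(W)\ot\Gamma(W)$, with differential $\sum_a\xi_a\partial_a$, is quasi-isomorphic to $k$.

\begin{proposition}\label{prop:T}
There is a dg algebra $\cT$ in $\bar H$-modules, containing $B$ and $\Lambda(W)$ as equivariant subalgebras of cycles, with the following properties.
\begin{enumerate}
\item[(i)] $\Lambda(W)$ is graded central, and $bt=(b_1\act t)b_2$ for $b\in B$ and $t\in\cT$.
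\item[(ii)] $\cT$ is a complex of free right $B$-modules. The complex $\Hom_B(\cT,M)$ has finite dimensional cohomology for every finite dimensional $B$-module $M$.
\item[(iii)] The augmentation of $\cT\ot\Gamma(W)$, with differential $d_\cT+\sum_a\xi_a\partial_a$, is a quasi-isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K=U\ot\Lambda(W)$ be the Koszul complex, with $d\xi_a=w_a$ and with $\Lambda(W)$ coinvariant. By (1), (2) and Lemma~\ref{lem:central}, it is a dg algebra in Yetter--Drinfeld modules, and
\begin{equation}\label{eq:rule}
xt=(-1)^{|x||t|}(x_{-1}\act t)\,x_0
\end{equation}
for all $x,t\in K$.

Let $V$ be a graded $\bar H$-module, with tensor algebra $T(V)$. Imposing \eqref{eq:rule} for $x\in K$ and $t\in T(V)$ makes $T(V)\ot K$ an algebra in $\bar H$-modules, namely the braided tensor product. The rule is multiplicative in $t$. So it holds for all $x\in K$ and all $t\in T(V)\ot K$.

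We construct $V=\bigoplus_{n\ge1}V_n$ and a differential by induction. Suppose that $T(V_{\le n})\ot K$ is already a dg algebra. Let $V_{n+1}$ be a copy of the $\bar H$-module of $n$-cycles in its augmentation ideal, and let $d$ identify $V_{n+1}$ with these cycles. This extends to a derivation. Indeed, applying $d$ to the relation \eqref{eq:rule} for $(x,v)$ gives a signed sum of the relations for $(dx,v)$ and $(x,dv)$, because the differential of $K$ is colinear.

The resulting dg algebra $\tilde U=T(V)\ot K$ is quasi-isomorphic to $k$. It is nonnegatively graded and free as a graded right $K$-module, hence semifree over $K$. In particular it is a free resolution of $k$ over $U$.

The space $W\subset U$ is central in $\tilde U$, and $U/UW=B$ by (3). Put
\[
\cT=\tilde U/\tilde UW=\tilde U\ot_UB.
\]
Property (i) follows from \eqref{eq:rule} and colinearity of $\phi$. The complex $\Hom_B(\cT,M)$ computes $\Ext^*_U(k,M)$, so (ii) follows from (4).

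Finally, let $\tilde B=B\ot\Lambda(W)\ot\Gamma(W)$, with Tate's differential. In the composite $K\to\tilde B\to B$, both the second map and the composite are quasi-isomorphisms. Hence so is $K\to\tilde B$. Since $\tilde U$ is semifree over $K$, the map
\[
\tilde U\longrightarrow\tilde U\ot_K\tilde B=\cT\ot\Gamma(W)
\]
is a quasi-isomorphism. This proves (iii).
\end{proof}

\section{Finite generation of cohomology}\label{sect:fg}

We now combine the resolution of Proposition~\ref{prop:T} with the results of Section~\ref{sect:dg}.

\begin{theorem}\label{thm:main}
Let $H\to Q$ be a surjection of finite dimensional Hopf algebras with integrable kernel $B$. If $Q$ is of finite type, then so is $H$.
\end{theorem}

\begin{proof}
We keep the notation of Section~\ref{sect:int}. Let $P$ be a Sylow $p$-subgroup of $F$. By Lemma~\ref{lem:sylow} the algebra $Q_P$ is of finite type, and it suffices to prove the same for $H_P$.

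\emph{Step 1: twisting the cycles.} Choose $r\ge1$ at least the height of $G^0$, and put $q=p^r$. Then $G$ acts on the Frobenius twist $W^{(r)}$ through $F$. Place $W^{(r)}$ in degree $2q-1$, with basis $\theta_a$ corresponding to $w_a$. Define
\[
\cS=\cT\ot\Gamma(W)\ot\Lambda(W^{(r)}),\qquad
d=d_\cT+\sum_a\xi_a\partial_a+\sum_a\theta_a\partial_a^{\,q}.
\]

Each $\partial_a^{\,q}$ is a derivation, since $q$ is a power of $p$. The $\partial_a$ commute, and the $\xi_a$ and $\theta_a$ are odd central cycles of square zero. So $d$ is a derivation with $d^2=0$.

Under a change of basis over any commutative $k$-algebra, the $\partial_a^{\,q}$ transform by the Frobenius twist of the matrix which transforms the $\partial_a$. So both sums are $\mathrm{GL}(W)$-equivariant. By Lemma~\ref{lem:central}, $\cS$ is a dg algebra in $\bar H$-modules. By \eqref{eq:Btriv} and Proposition~\ref{prop:T}(i), we have
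\begin{equation}\label{eq:inner}
bs=(b_1\act s)b_2\qquad(b\in B,\ s\in\cS).
\end{equation}

\emph{Step 2: a dg algebra over $H_P$.} Define a product on $\cS\ot_BH$ by
\[
(s\ot h)(s'\ot h')=s(h_1\act s')\ot h_2h'.
\]
It is well defined in the first argument by \eqref{eq:inner}. It is well defined in the second because $(h_1\act b)h_2=hb$. By \eqref{eq:graded},
\[
D=\cS\ot_BH_P
\]
is a dg subalgebra, and $h\mapsto1\ot h$ is a map of dg algebras $H_P\to D$.

\emph{Step 3: $D$ is of finite type.} The $\theta_a$ are cycles which graded commute with $\cS$. For $h\in H_g$ and $\theta\in W^{(r)}$ we have $h\theta=(g\act\theta)h$ in $D$.

As $P$ is a $p$-group, there is a basis $\theta'_1,\dots,\theta'_n$ of $W^{(r)}$ such that $g\act\theta'_i-\theta'_i$ lies in the span of $\theta'_1,\dots,\theta'_{i-1}$ for all $g\in P$. Put $D_i=D/(\theta'_1,\dots,\theta'_i)$. Then $\theta'_{i+1}$ is a graded central cycle in $D_i$, and $D_i$ is free over $\Lambda(\theta'_{i+1})$.

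The last quotient is $D_n=(\cT\ot\Gamma(W))\ot_BH_P$. Since $H_P$ is a projective $B$-module, Proposition~\ref{prop:T}(iii) gives a quasi-isomorphism of dg algebras
\[
D_n\longrightarrow k\ot_BH_P=Q_P.
\]
So $D_n$ is of finite type. Proposition~\ref{prop:cycle}, applied $n$ times, shows that $D=D_0$ is of finite type.

\emph{Step 4: returning to $H_P$.} For a finite dimensional $H_P$-module $M$ we have
\[
\RHom_{H_P}(D,M)=\RHom_B(\cS,M).
\]
Let $\Gamma_{<q}\subset\Gamma(W)$ be the joint kernel of the $\partial_a^{\,q}$. It is finite dimensional, spanned by the monomials with all exponents less than $q$. With differential $\sum_a\theta_a\partial_a^{\,q}$, the sequence
\[
0\to\Gamma_{<q}\to\Gamma(W)\to\Gamma(W)\ot\Lambda^1(W^{(r)})\to\cdots\to\Gamma(W)\ot\Lambda^n(W^{(r)})\to0
\]
is exact. Indeed, it arises from the tensor product of the $n$ one-variable sequences, and in one variable $\partial^q$ is surjective.

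It follows that $\cT\ot\Gamma_{<q}\to\cS$ is a quasi-isomorphism of complexes of right $B$-modules. Filtering by divided power degree exhibits $\cT\ot\Gamma_{<q}$ as a finite iterated extension of shifts of $\cT$. By Proposition~\ref{prop:T}(ii), $\RHom_B(\cS,M)$ is finite. Lemma~\ref{lem:coind} now shows that $H_P$ is of finite type.
\end{proof}

\section{Cocommutative kernels}\label{sect:cocomm}

We first treat kernels generated by primitive elements, and then proceed by induction. Throughout, $H$ is a finite dimensional Hopf algebra.

\subsection{Primitive elements}

\begin{theorem}\label{thm:prim}
Let $\n$ be a restricted Lie algebra of primitive elements of $H$ which is stable under the adjoint action. If $H/\n H$ is of finite type, then so is $H$.
\end{theorem}

\begin{proof}
The subalgebra $B$ generated by $\n$ is a normal Hopf subalgebra, isomorphic to the restricted enveloping algebra $u(\n)$. We construct an integration with $\bar H=H$.

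For $x\in\n$ we have
\[
\Delta(h\act x)=(h\act x)\ot1+h_1S(h_3)\ot h_2\act x.
\]
Since $h\act x$ is primitive, it follows that
\begin{equation}\label{eq:prim}
h_1S(h_3)\ot h_2\act x=1\ot h\act x.
\end{equation}
By Lemma~\ref{lem:central}, $H$ acts on $\n$ through a finite group scheme. This group scheme acts on $B$ by algebra automorphisms, so it preserves the bracket and the $p$-th power map of $\n$. It therefore acts on the enveloping algebra $U=U(\n)$, and it preserves the span $W$ of the central elements $x^p-x^{[p]}$.

Let $\phi:U\to B$ be the projection, and give $U$ the coaction $(\phi\ot1)\Delta$. The elements of $U$ which satisfy the Yetter--Drinfeld identity form a subalgebra. By \eqref{eq:prim} this subalgebra contains $\n$, so it is all of $U$.

An element $\phi(x)$ acts on $U$ by the adjoint action of $x$, which gives condition (1). Condition (2) holds because $W$ consists of central primitive elements in $\ker\phi$. By the Poincar\'e--Birkhoff--Witt theorem, $U$ is free over the polynomial ring $S(W)$ with fiber $B$, which gives (3). The Chevalley--Eilenberg resolution gives (4). Theorem~\ref{thm:main} now applies.
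\end{proof}

\subsection{Finite group schemes as kernels}

\begin{theorem}\label{thm:cocomm}
Let $B$ be a cocommutative normal Hopf subalgebra of $H$ such that
\[
\Delta(h\act b)=(h_1\act b_1)\ot(h_2\act b_2)\qquad(h\in H,\ b\in B).
\]
If $Q=H/B^+H$ is of finite type, then so is $H$.
\end{theorem}

\begin{proof}
We induct on $\dim B$. The space $\n$ of primitive elements of $B$ is stable under $H$. If $\n\ne0$, the induction hypothesis applies to the image of $B$ in $H/\n H$, and we conclude by Theorem~\ref{thm:prim}.

If $\n=0$, then $B=kN$ for a finite group $N$. For $x\in N$ the hypothesis reads
\[
h_1xS(h_3)\ot h_2\act x=h_1xS(h_2)\ot h_3\act x.
\]
Cancelling $h_1x$ gives $h_2\ot h_1\act x=h_1\ot h_2\act x$. So $H$ acts on $kN$ through a group scheme of Hopf automorphisms, that is, through a subgroup $F\subset\mathrm{Aut}(N)$. Moreover $\O(F)$ is central in $H^*$.

Grade $H$ by $F$, and let $P$ be a Sylow $p$-subgroup. By Lemma~\ref{lem:sylow} it suffices to treat $H_P$, which is a Hopf subalgebra by centrality. Its image in $Q$ is of finite type. The kernel of $H_P$ onto this image is $kN_P$, where $N_P\subset N$ consists of the elements whose inner automorphism lies in $P$. The group $N_P$ is a $p$-group modulo its center, so it is nilpotent.

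If $p$ does not divide $|N_P|$, then $kN_P$ is semisimple. It is integrable with $\bar H=H_P$, $U=kN_P$ and $W=0$, and we are done.

Otherwise $P$ fixes an element $z$ of order $p$ in the unique Sylow $p$-subgroup of $N_P$. This element is central in $H_P$. The quotient $H_P/(z-1)$ is of finite type by induction. The kernel $k\langle z\rangle$ is integrable with $\bar H=k$, $U=k[t]$ and $W=k(t^p-1)$. Theorem~\ref{thm:main} completes the proof.
\end{proof}

If $H$ is cocommutative, the hypothesis holds with $B=H$ and $Q=k$. So the group algebra of every finite group scheme is of finite type, which is the theorem of \cite{FS}.

We also obtain a result on the bosonization problem studied in \cite{AJN}, with no restriction on the base beyond finite type.

\begin{corollary}
Let $K$ be a Hopf algebra of finite type. Let $R$ be a finite dimensional connected graded Hopf algebra in Yetter--Drinfeld modules over $K$, with trivial coaction. Then $R\#K$ is of finite type. In particular, this holds when $K=kG$ and $G$ is any finite group scheme acting on $R$ by graded Hopf automorphisms.
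\end{corollary}

\begin{proof}
The braiding is the flip, so $R$ is an ordinary Hopf algebra. Suppose $R\ne k$, and let $\n$ be the space of primitive elements of the largest possible degree.

Let $z\in\n$, and let $x\in R$ be homogeneous of positive degree. Then
\[
\Delta[z,x]=[z,x_1]\ot x_2+x_1\ot[z,x_2].
\]
By induction on the degree of $x$, the commutator $[z,x]$ is primitive, hence zero. Likewise $z^p=0$.

So $\n$ is a restricted Lie algebra of primitive elements of $R\#K$ which is stable under the adjoint action. The quotient is $(R/\n R)\#K$. We conclude by Theorem~\ref{thm:prim} and induction on $\dim R$.
\end{proof}

\section{Commutative kernels}\label{sect:comm}

Let $B$ be a commutative normal Hopf subalgebra of $H$, and put $Q=H/B^+H$. In this section we show that integrability of $B$ reduces to a question about a group scheme acting on a commutative algebra.

\subsection{Equivariant complete intersections}

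\begin{lemma}
There is a surjection of Hopf algebras $Q\to kG$, with $G$ a finite group scheme, through which $H$ acts on $B$.
\end{lemma}

\begin{proof}
As $B$ is commutative, it acts trivially on itself. So the action factors through $Q$. Project the first factor of
\[
\Delta(h\act b)=h_1b_1S(h_3)\ot h_2\act b_2
\]
to $Q$. Since $\Delta(B)\subset B\ot B$, we get $1\ot h\act b=h_1S(h_3)\ot h_2\act b$ in $Q\ot B$. Now apply Lemma~\ref{lem:central}.
\end{proof}

Fix any such surjection. We call $B$ a \emph{$G$-equivariant complete intersection} if $B=U/(W)$ as a $G$-algebra, where:
\begin{itemize}
\item $U$ is a commutative Noetherian $G$-algebra which is regular at the augmentation ideal;
\item $W\subset U$ is a $G$-submodule with a basis that is a regular sequence.
\end{itemize}

\begin{theorem}\label{thm:comm}
If $Q$ is of finite type and $B$ is a $G$-equivariant complete intersection, then $H$ is of finite type.
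\end{theorem}

\begin{proof}
Take $\bar H=kG$ and give $U$ the trivial coaction. Since $kG$ is cocommutative, $U$ is a Yetter--Drinfeld algebra. The projection $U\to B$ is colinear, because $B$ maps to the scalars in $kG$. Conditions (1) and (2) are then immediate. Conditions (3) and (4) follow from regularity of the sequence and of $U$. So Theorem~\ref{thm:main} applies.
\end{proof}

Let $m_B$ be the augmentation ideal of $B$. Following the terminology of \cite{FN}, we call a $G$-linear section of $m_B\to m_B/m_B^2$ a \emph{quasi-logarithm}.

\begin{corollary}\label{cor:frob}
Suppose that $Q$ is of finite type, and that $B\cong\O(\G_{(r)})$ as an algebra for a smooth algebraic group $\G$. Then $H$ is of finite type in each of the following cases.
\begin{enumerate}
\item[(a)] $G$ has height at most $r$, and its action on $B$ lifts to the local ring $\O_{\G,1}$.
\item[(b)] $B$ has a quasi-logarithm.
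\end{enumerate}
\end{corollary}

\begin{proof}
In case (a), take $U=\O_{\G,1}$. Let $W$ be spanned by the $p^r$-th powers of a regular system of parameters. By the height assumption, $G$ acts trivially on $W$.

In case (b), put $V=m_B/m_B^2$ and $U=S(V)$. Let $W=V^{(r)}$ be the span of the $p^r$-th powers of elements of $V$. The quasi-logarithm gives an equivariant surjection $U/(W)\to B$, which is bijective by a dimension count.
\end{proof}

For the Drinfeld double of $\G_{(r)}$, case (a) applies with $Q=k\G_{(r)}$ and the conjugation action. This $Q$ is of finite type by Theorem~\ref{thm:cocomm}, so we recover the finite generation theorem of \cite{FN}. In the corollary, however, $Q$ need not be cocommutative, $G$ need not respect the group law of $\G_{(r)}$, and the extension may be twisted by any cocycle.

Since Theorems~\ref{thm:cocomm} and~\ref{thm:comm} allow any quotient of finite type, they may be iterated in any order.

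\subsection{Nonlinear actions}

One would like to replace the $G$-module $W$ by the maximal ideal of an arbitrary smooth base $Z$ with a $G$-action. The exterior algebra of cycles in Proposition~\ref{prop:T} would then be replaced by $k\ot_Z^{\mathrm L}k$. The following example shows that this complex need not be equivariantly formal.

\begin{example}\label{ex:nonformal}
Let $p=2$ and $Z=k[\![u,v,s]\!]$. Let $G=\langle\sigma\rangle$ of order $2$ act by
\[
\sigma(u)=v,\qquad\sigma(v)=u,\qquad\sigma(s)=s+uv.
\]
Write $m$ for the maximal ideal, and put $W=m/m^2$. By the bar construction, the extension class joining $\mathrm{Tor}^Z_1(k,k)=W$ to $\mathrm{Tor}^Z_2(k,k)=\Lambda^2W$ is represented by
\[
0\to\Lambda^2W\to m\ot_Zm\to m\to W\to0.
\]
This sequence maps, by the identity on the two ends, to
\[
0\to\Lambda^2W\to W\ot W\to m/m^3\to W\to0.
\]

Pull the class back along the invariant vector $s\in W$. In $m/m^3$ we have $(\sigma-1)s=uv$. This element lifts to $u\ot v$, and $(1+\sigma)(u\ot v)=u\ot v+v\ot u$. So the resulting element of
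\[
H^2(G,\Lambda^2W)=(\Lambda^2W)^G/(1+\sigma)\Lambda^2W
\]
is the class of $u\wedge v$. It is nonzero, since $(1+\sigma)\Lambda^2W$ is spanned by $(u+v)\wedge s$. Hence $k\ot^{\mathrm L}_Zk$ is not formal as a complex of $G$-modules.
\end{example}

As we read it, this example contradicts the equivariant formality asserted for arbitrary actions in Lemma~3.1 of the arXiv version of \cite{Negron}. We therefore make no use of that lemma. We do not claim that the finite generation theorem of \cite{Negron} fails. Whether Theorem~\ref{thm:comm} holds for every commutative kernel is left open here.

\begin{thebibliography}{99}

\bibitem{AJN}
N.~Andruskiewitsch, D.~Jaklitsch, V.~C. Nguyen, A.~Oswald, J.~Plavnik, A.~V. Shepler, and X.~Wang.
On the finite generation of the cohomology of bosonizations. arXiv:2506.05267.

\bibitem{AN}
N.~Andruskiewitsch and S.~Natale.
On the finite generation of the cohomology of abelian extensions of Hopf algebras. arXiv:2407.05881.

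\bibitem{EO}
P.~Etingof and V.~Ostrik.
Finite tensor categories. {\em Mosc. Math. J.}, 4:627--654, 2004.

\bibitem{Evens}
L.~Evens.
The cohomology ring of a finite group. {\em Trans. Amer. Math. Soc.}, 101:224--239, 1961.

\bibitem{FN}
E.~M. Friedlander and C.~Negron.
Cohomology for Drinfeld doubles of some infinitesimal group schemes. arXiv:1709.09217.

\bibitem{FP}
E.~M. Friedlander and B.~J. Parshall.
Cohomology of Lie algebras and algebraic groups. {\em Amer. J. Math.}, 108:235--253, 1986.

\bibitem{FS}
E.~M. Friedlander and A.~Suslin.
Cohomology of finite group schemes over a field. {\em Invent. Math.}, 127:209--270, 1997.

\bibitem{Gulliksen}
T.~H. Gulliksen.
A change of ring theorem with applications to Poincar\'e series and intersection multiplicity. {\em Math. Scand.}, 34:167--183, 1974.

\bibitem{Montgomery}
S.~Montgomery.
{\em Hopf algebras and their actions on rings}. CBMS 82, Amer. Math. Soc., 1993.

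\bibitem{Negron}
C.~Negron.
Finite generation of cohomology for Drinfeld doubles of finite group schemes. arXiv:2005.14106.

\bibitem{NP}
C.~Negron and J.~Pevtsova.
Support for integrable Hopf algebras via noncommutative hypersurfaces. {\em Int. Math. Res. Not.}, 2023.

\bibitem{Skryabin}
S.~Skryabin.
Projectivity and freeness over comodule algebras. {\em Trans. Amer. Math. Soc.}, 359:2597--2623, 2007.

\bibitem{Tate}
J.~Tate.
Homology of Noetherian rings and local rings. {\em Illinois J. Math.}, 1:14--27, 1957.

\bibitem{TvdK}
A.~Touz\'e and W.~van der Kallen.
Bifunctor cohomology and cohomological finite generation for reductive groups. {\em Duke Math. J.}, 151:251--278, 2010.

\bibitem{Wilkerson}
C.~Wilkerson.
The cohomology algebras of finite dimensional Hopf algebras. {\em Trans. Amer. Math. Soc.}, 264:137--150, 1981.

\end{thebibliography}

\end{document}
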